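\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bz{{\mathbb Z}}
\newcommand\br{{\mathbb R}}
\newcommand\bc{{\mathbb C}}
\newcommand\ba{{\mathbb A}}
\newcommand\Ic{{\mathcal I}}
\newcommand\Jc{{\mathcal J}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Vc{{\mathcal V}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fc{{\mathfrak c}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\DeclareMathOperator\spec{Spec}
\DeclareMathOperator\lct{lct}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\tr{tr}

\title[The Newton algorithm in several variables]{The Newton algorithm in several variables: bounded depth and applications to the log canonical threshold and the motivic zeta function}
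\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two variables the log canonical threshold of an ideal can be read off from one Newton polygon, if the coordinates are well chosen. We extend this to $n$ variables: at most $(n-1)^2$ successive Newton polyhedra are needed, whatever the ideal. More generally, for $n\geq 3$ and $a\geq 1$, a divisor of log discrepancy at most $a$ for a log canonical pair on a smooth $n$-fold is reached by at most $n^2+\log_2a$ weighted blow-ups. In characteristic zero this proves Ishii's conjecture on divisors computing minimal log discrepancies with $n^2+\log_2n$ in place of $n-1$. We also construct ideals whose threshold requires at least about $\sqrt{2n}$ polyhedra.
\end{abstract}

\maketitle

\section{Introduction}

Cassou-Nogu\`es and Veys compute in \cite{CV} the motivic zeta function of an ideal in $\bc[[x,y]]$ from the polygons produced by the Newton algorithm. They prove that the log canonical threshold, which gives the largest candidate pole, needs only one of these polygons: in suitable coordinates it is visible on the first one \cite[Theorem 6.5]{CV}. For principal ideals this goes back to Varchenko, see \cite[Theorem 6.40]{KSC}. Kawakita \cite{Ka} showed that one weighted blow-up also computes the minimal log discrepancy on a smooth surface.

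In three variables one polyhedron is no longer enough, see \cite[Example 3.3]{I}. Ishii conjectured that on a smooth $n$-fold the minimal log discrepancy is always computed by a divisor obtained by at most $n-1$ weighted blow-ups \cite[Conjecture 1.4]{I}. She proved this for $n=3$ under a generality assumption on the ideal. To our knowledge, no bound depending on $n$ alone was known for any $n\geq4$, even for the log canonical threshold.

\smallskip
Here we prove such a bound in every dimension, in characteristic zero and without any assumption on the ideal. The {\em depth} of a divisor is the number of Newton polyhedra needed to reach it; each of them corresponds to one weighted blow-up. Our main result (Theorem \ref{main}) implies that for $n\geq3$ a divisor of log discrepancy $a$ for a log canonical pair has depth at most
$$(n-1)^2\quad\text{if } a=0,\qquad\qquad n^2+\log_2\max(a,1)\quad\text{in general}.$$
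So the log canonical threshold is read off from one of the first $(n-1)^2$ Newton polyhedra (Theorem \ref{lct}), and the minimal log discrepancy is computed after at most $n^2+\log_2n$ weighted blow-ups (Corollary \ref{mld}). For the motivic zeta function it means that a divisor of depth $d$ only contributes arcs whose excess codimension is exponential in $d$ (Corollary \ref{zeta}).

The bound has to grow with $n$: in $m(m+1)/2$ variables we construct an ideal whose threshold requires at least $m$ polyhedra (Theorem \ref{lower}). We do not obtain Ishii's value $n-1$, and we do not determine the true order of growth.

\smallskip
The two-variable proofs rest on the fact that conjugate Puiseux expansions carry equal shares of a bounded multiplicity. We replace this fact by a count of connected components, in the spirit of the Koll\'ar--Shokurov connectedness theorem, and the multiplicity by the colength of a multiplier ideal on a general linear section. The binomial coefficients that appear are those of Helmke's bound for multiplicities of log canonical centres \cite{H}.

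\medskip
Section 2 sets up the Newton algorithm in $n$ variables, and section 3 counts conjugate expansions. The main theorem and its applications are in section 4. Section 5 contains the lower bound.

\section{Newton algorithm for a divisor}

Throughout, $k$ is an algebraically closed field of characteristic zero and $R_1=k[[x_1,\dots,x_n]]$, with $n\geq2$ and maximal ideal $\fm$.

\subsection{Newton polyhedron}
The rings $R$ that we meet are completed local rings of smooth $k$-varieties, at points that need not be closed. By {\em coordinates} on $R$ we mean a regular system of parameters. A divisorial valuation is a positive multiple of $\ord_E$ for a divisor $E$ over $R$. Its log discrepancy $A_R$ is defined by $A_R(\ord_E)=1+\ord_E K_{W/R}$, where $W$ is a smooth model containing $E$, and by homogeneity. We write $A=A_{R_1}$. The value of a vector or a matrix is the minimum of the values of its entries.

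A local ring and its completion have the same ideals of finite colength, and the same divisorial valuations centred at the closed point. Log discrepancies are unchanged by completion and by finite extension of the coefficient field; see \cite{JM} and \cite[Remark 3.2]{I}. For coordinates $z_0,\dots,z_r$ we have
\begin{equation}\label{sum}
A_R(v)\geq v(z_0)+\dots+v(z_r),
\end{equation}
with equality if $v$ is monomial in $z$. If $R_1\to R$ comes from a dominant generically finite morphism with Jacobian determinant $\Delta$, then
\begin{equation}\label{jac}
A(v)=A_R(v)+v(\Delta).
\end{equation}

An {\em $\br$-ideal} is a formal product $\fa=\prod_j\Ic_j^{a_j}$ of non-zero proper ideals with real exponents $a_j\geq0$. Given $\fa$ in $R_1$ we put
$$\lambda(v)=A(v)-v(\fa),$$
and we call $\fa$ {\em log canonical} if $\lambda\geq0$ on all divisorial valuations. The {\em log canonical threshold} $\lct(\Ic)$ is the minimum of $A(v)/v(\Ic)$.

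The Newton polyhedron of $\Ic R$ in the coordinates $z$ is the convex hull of the sets $\alpha+\br_+^{r+1}$, where $z^\alpha$ occurs in some element of $\Ic R$. A weight $w\in\bz_{>0}^{r+1}$ defines a face, with equation $\langle w,\alpha\rangle=N$, and a monomial valuation $v_w$ with $v_w(\Ic)=N$. If $\Delta$ is a unit times $z_0^{\nu-1}$, then
\begin{equation}\label{invariant}
\frac{A(v_w)}{v_w(\Ic)}=\frac{\nu w_0+w_1+\dots+w_r}{N}.
\end{equation}
For $r=1$ this is the {\em invariant} of the face in \cite{CV}.

\subsection{Newton maps}
Let $v$ be a divisorial valuation centred at the closed point of $R=\kappa[[z_0,\dots,z_r]]$. Let $w$ be the primitive integer vector proportional to $(v(z_0),\dots,v(z_r))$. Choose a basis $\xi_0,\dots,\xi_r$ of the group of Laurent monomials in $z$, such that $\xi_0$ has weight $1$ and the others have weight $0$. The ring
$$R_w=R[\xi_0,\xi_1^{\pm1},\dots,\xi_r^{\pm1}]$$
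is a chart of the weighted blow-up with weight $w$. It is regular along the exceptional divisor $\xi_0=0$, which is a torus over $\kappa$. Let $\fp\ni\xi_0$ be the centre of $v$ on $R_w$, and $R'$ the completion of $(R_w)_\fp$. We call $R\to R'$ a {\em Newton map along $v$}. For $r=1$ and $\fp$ maximal these are the Newton maps of \cite{CV}.

In $R'$ each $z_i$ is a unit times $\xi_0^{w_i}$, and the Jacobian is a unit times $\xi_0^{w_0+\dots+w_r-1}$. Moreover $\fp=(\xi_0)$ if and only if $v$ is monomial in $z$.

\begin{definition}
Let $E$ be a divisor centred at the origin and $v=\ord_E$. A {\em Newton chain} for $v$ is a sequence $R_1\to\dots\to R_d$ in which each arrow is a Newton map along $v$, followed by a finite extension of the coefficient field to which $v$ is extended. The {\em depth} $d(E)$ is the least $d$ such that, for some chain, $v$ is monomial in some coordinates of $R_d$.
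\end{definition}

Thus $E$ is obtained by $d(E)$ weighted blow-ups at smooth points, with extension of coefficient fields allowed as in \cite[Definition 3.1]{I}. If the centre of $E$ is not the origin, we first localize at that centre, complete, and pass to the algebraic closure of the coefficient field. This gives the same situation in fewer variables. In one variable the depth is $1$.

\medskip
\noindent{\bf Example 1.} Let $\Ic=(x_1x_3-x_2^2)+\fm^4$ in three variables. The substitution
$$x_1=e,\qquad x_2=e\xi,\qquad x_3=e(\xi^2+y)$$
is a Newton map to $k(\xi)[[e,y]]$ with $\nu=3$. The ideal becomes $e^2(y,e^2)$. The second Newton polygon has the face $\alpha_0+2\alpha_1=4$, with invariant $5/4$.

\subsection{Newton algorithm}\label{algorithm}
Fix $v=\ord_E$, centred at the origin. Let $1\leq s\leq n-1$, and write $r=n-s$ and $x''=(x_{s+1},\dots,x_n)$. A ring $R$ in a Newton chain is in {\em normal form of rank $s$} if
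$$R=\Oc[[y_1,\dots,y_r]],\qquad \Oc=\kappa[[e]],\qquad x_1,\dots,x_s\in\Oc,\qquad x''=c+\delta y,$$
where $k\subset\kappa$, $c\in(e\Oc)^r$ and $0\neq\delta\in\Oc$. Then $\kappa$ has transcendence degree $n-\dim R=s-1$ over $k$. The ring $R_1$ is in normal form of rank $1$, with $e=x_1$ and $y=x''$.

One {\em step} of the algorithm consists of three operations.
\begin{enumerate}
\item[(a)] Choose a finite extension of $\kappa$, an extension of $v$, and a translation $y\mapsto y-h$ with $h\in(e\Oc)^r$, so that $t=v(y)$ is as large as possible. The maximum exists by (\ref{sum}).
\item[(b)] Apply a general element of $GL_r(k)$ to $x''$, $c$ and $y$. Then $v(y_i)=t$ for all $i$.
\item[(c)] Perform the Newton map $R\to R'$ along $v$ in the coordinates $(e,y)$. Its weight is $(q,p,\dots,p)$, where $t/v(e)=p/q$ in lowest terms.
\end{enumerate}

\begin{lemma}\label{normal}
Let $j$ be the transcendence degree over $\kappa$ of the residue field of $R'$.
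\begin{enumerate}
\item If $j=r$, then $v$ is monomial in $(e,y)$.
\item If $j<r$, then after renumbering the entries of $x''$ the ring $R'$ is in normal form of rank $s+j$. Its data satisfy $\kappa\subset\kappa'$ and
$$e=\gamma\, e'^{\,q},\qquad \delta'=\delta\, e'^{\,p},\qquad c_i'=c_i+\gamma_i\delta'\quad(j<i\leq r),$$
with $\gamma$ and the $\gamma_i$ non-zero elements of $\kappa'$.
\item If $j=0$, then $q\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\dim R'=r+1-j$, which gives (1).

The monomials $\eta_i=y_i^q/e^p$ generate a subgroup of finite index in the group of monomials of weight $0$. After renumbering, the residues of $\eta_1,\dots,\eta_j$ therefore form a transcendence basis over $\kappa$. By Hensel's lemma $\kappa(\eta_1,\dots,\eta_j)$ lies in a coefficient field $\kappa'$ of $R'$. Also by Hensel's lemma, $e=\gamma e'^{\,q}$ with $\gamma\in\kappa'$ and $e'$ a unit times $\xi_0$.

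The units $\zeta_i=y_i/e'^{\,p}$ satisfy $\zeta_i^q=\gamma^p\eta_i$. For $i\leq j$ they are algebraic over $\kappa'$, so they belong to $\kappa'$. For $i>j$ write $\zeta_i=\gamma_i+y_i'$, with $\gamma_i\in\kappa'$ and $y_i'$ in the maximal ideal.

Let $\fn=(e',y'_{j+1},\dots,y'_r)$. The elements $\xi_1,\dots,\xi_r$ are Laurent monomials in $\gamma$ and the $\zeta_i$. Hence the image of $R_w$ in $R'/\fn$ lies in the field $\kappa'$, and $\fp\subset\fn$. So $e',y'_{j+1},\dots,y'_r$ are coordinates on $R'$. Now (2) follows from $x_{s+i}=c_i+\delta e'^{\,p}\zeta_i$.

If $j=0$ and $q=1$, then $\kappa'$ is finite over $\kappa$, $e'\in\kappa'e$, and $v(y_i-\gamma_ie'^{\,p})>t$ for all $i$. This contradicts (a).
\end{proof}

We stop when $j=r$, and we call a step {\em ramified} if $j=0$. No step increases the positive integer $v(e)$, and a ramified step divides it by at least $2$. There are at most $n-1$ other steps, including the last one. So the algorithm ends, and
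\begin{equation}\label{count}
d(E)\leq n-1+\#\{\text{ramified steps}\}.
\end{equation}
At every stage the Jacobian is a unit times a power of $e$.

\section{Counting conjugate expansions}

We use two facts on multiplier ideals \cite[Theorems 9.4.1 and 9.5.1]{L}. Let $\fc$ be an $\br$-ideal on a smooth variety $X$, and $\mu:W\to X$ a log resolution on which $\fc$ defines the divisor $C$. Then $\Jc(\fc)=\mu_*\Oc_W(K_{W/X}-\lfloor C\rfloor)$.
\begin{itemize}
\item {\em Local vanishing}: $R^1\mu_*\Oc_W(K_{W/X}-\lfloor C\rfloor)=0$.
\item {\em Restriction}: let $H=\{\pi=0\}$ be a smooth hypersurface on which no factor of $\fc$ vanishes identically. Then $\Jc(\fc|_H)\subset\Jc(\fc\cdot\pi^\eta)\,\Oc_H$ for $0\leq\eta<1$.
\end{itemize}
Real exponents reduce to rational ones, since a small increase does not change $\lfloor C\rfloor$.

\begin{lemma}\label{components}
Let $S$ be a local ring of dimension at least $2$ of a smooth variety, $\pi\in S$ a regular parameter and $H=\spec S/(\pi)$. Let $\fc$ be an $\br$-ideal whose factors have finite colength. Let $\mu:W\to\spec S$ be a log resolution of $\pi$ and of these factors, which is an isomorphism outside the closed point. Let $F$ be the sum of the components $G$ of $\mu^*H$ for which
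$$\frac{A_S(\ord_G)-\ord_G\fc}{\ord_G\pi}$$
is minimal. If $F$ is exceptional, then its number of connected components is at most the colength of $\Jc(\fc|_H)$.
\end{lemma}

\begin{proof}
Let $\theta$ be the minimum and $\Theta=K_{W/S}-C-\theta\mu^*H$. The coefficients of $\Theta$ are at least $-1$, with equality exactly along $F$. So $P=\lceil\Theta\rceil+F$ is effective and has no component in common with $F$. Put $\eta=\theta-\lfloor\theta\rfloor$ and
$$M=\lceil\Theta\rceil+\lfloor\theta\rfloor\mu^*H=K_{W/S}-\lfloor C+\eta\mu^*H\rfloor .$$
Since $M$ and $F$ are exceptional,
$$\Jc=\mu_*\Oc_W(M)=\Jc(\fc\cdot\pi^\eta)\qquad\text{and}\qquad\Jc'=\mu_*\Oc_W(M+F)$$
are ideals of finite colength in $S$. As $\mu^*H$ is principal, $M+F$ is linearly equivalent to $P$. Local vanishing gives
$$\Jc'/\Jc\cong H^0(F,\Oc_F(P))\supset H^0(F,\Oc_F).$$
Hence the length of $\Jc'/\Jc$ is at least the number of connected components of $F$.

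Because $F\leq\mu^*H$, the module $\Jc'/\Jc$ lies in the kernel of multiplication by $\pi$ on $S/\Jc$. This kernel has the same length as the cokernel $\Oc_H/\Jc\Oc_H$. By restriction, $\Jc\Oc_H$ contains $\Jc(\fc|_H)$.
\end{proof}

In the rest of this section $\fa$ is a log canonical $\br$-ideal in $R_1$ with $\fm$-primary factors. For a linear subspace $\Lambda\subset\ba^n$ and $\tau\geq0$, let $\ell(\Lambda,\tau)$ be the colength of $\Jc\big((\fa\cdot\fm^\tau)|_\Lambda\big)$. The next lemma is a standard application of Bertini's theorem.

\begin{lemma}\label{section}
Let $\Lambda$ be a general linear subspace of codimension $s$ through the origin, with $1\leq s\leq n-1$.
\begin{enumerate}
\item For $0\leq\tau<1$ we have $\ell(\Lambda,\tau)\leq\binom ns$.
\item Suppose that every divisor with $\lambda=0$ has a centre of dimension less than $s$ on the blow-up of the origin. Then $\ell(\Lambda,\tau)\leq\binom{n-1}{s-1}$ for small $\tau>0$.
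\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution $W\to\ba^n$ of $\fa$ and $\fm$ that is an isomorphism outside the origin. Let $C$ and $Z$ be the divisors of $\fa$ and $\fm$. The linear forms generate $\Oc_W(-Z)$, so $s$ general ones cut out a smooth subvariety $\tilde\Lambda$, transversal to all strata of the exceptional divisor. This is a log resolution over $\Lambda$, and by adjunction
$$K_{\tilde\Lambda/\Lambda}=(K_{W/\ba^n}-sZ)|_{\tilde\Lambda}.$$
All coefficients of $K_{W/\ba^n}-C+(1-\tau)Z$ exceed $-1$. Hence the multiplier ideal contains $\fm^{s+1}\Oc_\Lambda$, which has colength $\binom ns$.

In case (2), $\tilde\Lambda$ misses the components with $\lambda=0$. For small $\tau$ the coefficients of $(K_{W/\ba^n}-C-\tau Z)|_{\tilde\Lambda}$ then exceed $-1$, and the multiplier ideal contains $\fm^s\Oc_\Lambda$.
\end{proof}

\begin{prop}\label{key}
Suppose that the algorithm for $v$ performs $J\geq1$ consecutive ramified steps in rank $s$. Let $t$ be the value found in operation (a) of the following step, and let $\Lambda=\{x_1=\dots=x_s=0\}$. Then
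$$2^J\leq\ell(\Lambda,\tau)\qquad\text{for every }\tau>2^J\lambda(v)/t .$$
\end{prop}

\begin{proof}
Let $R=\Oc[[y]]$, with $\Oc=\kappa[[e]]$, be the ring after that operation (a). So $x''=c+\delta y$ and $v(y)=t$.

\smallskip
\noindent(i) {\em The conjugates of $c$.} Let $e_0,\dots,e_J=e$ and $\delta_0,\dots,\delta_J=\delta$ be the data before and after the $J$ steps. By Lemma \ref{normal},
$$e_{j-1}\in\kappa^*e_j^{q_j},\qquad\delta_j=\delta_{j-1}e_j^{p_j},\qquad q_j\geq2,\qquad\gcd(p_j,q_j)=1 .$$
The same lemma gives $c=b_j+\delta_jg_j$, where $b_j\in\kappa[[e_{j-1}]]^r$ and $g_j\in\Oc^r$ is non-zero modulo $e$. Put $t_j=v(\delta_j)$, so that $0<t_1<\dots<t_J$.

Let $G_j$ be the cyclic group of $\kappa$-automorphisms $e\mapsto\zeta e$ of $\Oc$ that fix $e_j$. It has index $q_j$ in $G_{j-1}$. An element $\sigma\in G_{j-1}\setminus G_j$ fixes $b_j$ and multiplies $\delta_j$ by a root of unity different from $1$. Hence $v(\sigma c-c)=t_j$.

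Choose $\sigma_j\in G_{j-1}\setminus G_j$ for each $j$, and let $\Sigma$ be the set of the $2^J$ products $\prod_{j\in I}\sigma_j$ with $I\subset\{1,\dots,J\}$. If the index sets of $\sigma$ and $\sigma'$ first differ at $j$, then $v(\sigma c-\sigma'c)=t_j\leq t_J$. In particular
$$D=\sum_{\sigma'\in\Sigma\setminus\{\sigma\}}v(\sigma c-\sigma'c)=\sum_{j=1}^J2^{J-j}t_j$$
does not depend on $\sigma\in\Sigma$.

\smallskip
\noindent(ii) {\em A model containing all conjugates.} The map $R_1\to R$ factors through $\hat S=\Oc[[x'']]$. Let $G_0$ act on $\hat S$ by fixing $x''$. It then fixes $R_1$, because $x_1,\dots,x_s\in\kappa[[e_0]]$.

Let $K=k(x_1,\dots,x_s)$. The residue field of $v|_K$ has transcendence degree at least $n-1-r=s-1$, so $\kappa$ is finite over it. Hence $\kappa((e))$ is finite over the completion of $K$. By Krasner's lemma it is the completion of a finite extension $K'$ of $K$ at a divisorial valuation. Let $\Oc_{K'}$ be the valuation ring and $\pi$ a uniformizer. Then $\hat S$ is the completion of
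$$S=\Oc_{K'}[x'']_{(\pi,x'')}.$$
This is a local ring of a smooth variety, generically finite over $\ba^n$, and its Jacobian is a unit times a power of $\pi$. The hypersurface $H=\{\pi=0\}$ is the germ of $\Lambda$ with scalars extended to $\kappa$.

Let $\Vc$ consist of the divisorial valuations centred at the closed point of $S$, together with the order along $H$, all normalized by $u(e)=v(e)$. They agree with $v$ on $\Oc$. The function $\lambda$ is non-negative and $G_0$-invariant on $\Vc$. By (\ref{jac}) it differs from $A_S(u)-u(\fa)$ by a constant.

\smallskip
\noindent(iii) {\em A perturbation.} Put $\rho=v(x''-c)=t_J+t$, and write $\rho/v(e)=p/q$ with positive integers $p,q$. Define
$$\fb_\sigma=\big((x''-\sigma c)^q+(e^p)\big)^{1/q},\qquad\fb=\prod_{\sigma\in\Sigma}\fb_\sigma,$$
where $(x''-\sigma c)$ is the ideal generated by the entries of this vector. Then $u(\fb_\sigma)=\min\{u(x''-\sigma c),\rho\}$. By (i), the sets
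$$B_\sigma=\{u\in\Vc\mid u(\fb_\sigma)>t_J\}$$
are pairwise disjoint, and $v\in B_1$.

Given $u$, choose $\sigma$ with $u(x''-\sigma c)$ maximal. Then $u(x''-\sigma'c)\leq v(\sigma c-\sigma'c)$ for $\sigma'\neq\sigma$, with equality if $u\in B_\sigma$. Therefore
\begin{equation}\label{balls}
u(\fb)=D+u(\fb_\sigma)\ \text{ on }B_\sigma,\qquad u(\fb)\leq D+t_J\ \text{ outside }\textstyle\bigcup_\sigma B_\sigma .
\end{equation}
Put $\epsilon=2^{-J}\tau>\lambda(v)/t$ and $\phi(u)=\lambda(u)-\epsilon u(\fb)$. For $u$ outside all the $B_\sigma$ we find
$$\phi(u)\geq-\epsilon(D+t_J)>\lambda(v)-\epsilon(D+\rho)=\phi(v).$$
So the minimum of $\phi$, which is attained on any log resolution, is attained only inside the $B_\sigma$. By (\ref{balls}), the map $u\mapsto u\circ\sigma^{-1}$ is a bijection from $B_1$ to $B_\sigma$ that preserves $\phi$. Hence every $B_\sigma$ contains a minimizer.

\smallskip
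\noindent(iv) {\em The count.} Apply Lemma \ref{components} to $\fc=\fa\cdot\fb^\epsilon$, with a resolution on which one minimizer from each $B_\sigma$ appears. The components of $F$ are minimizers of $\phi$. They are exceptional, since the order along $H$ lies in no $B_\sigma$.

Suppose that two components of $F$ meet, and consider the segment of normalized monomial valuations that joins them. On this segment $\phi$ is constant, $\lambda$ is non-negative and each $u(\fb_\sigma)$ is affine. The argument of (iii) shows that the segment is covered by the disjoint open sets $\{u(\fb_\sigma)>t_J\}$. So both components lie in the same $B_\sigma$.

Thus $F$ has at least $2^J$ connected components. Finally $\fb^\epsilon|_H$ is the $\tau$-th power of the maximal ideal, so $\Jc(\fc|_H)$ has colength $\ell(\Lambda,\tau)$.
\end{proof}

\section{The log canonical threshold}

We put
$$b(n)=n-1+\sum_{s=1}^{n-1}\Big\lfloor\log_2\binom ns\Big\rfloor .$$
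This is increasing in $n$, and $b(1)=0$. For $n\geq3$ we have $\binom ns<2^{n-1}$, and hence $b(n)\leq(n-1)^2$.

\begin{theorem}\label{main}
Let $\fa$ be a log canonical $\br$-ideal in $k[[x_1,\dots,x_n]]$. Let $E$ be a divisor centred at the origin, with log discrepancy $a=A(\ord_E)-\ord_E\fa$. Then
$$d(E)\leq\begin{cases}b(n)&\text{if }a<2^{-n},\\ b(n)+n+2+\log_2a&\text{if }a\geq2^{-n}.\end{cases}$$
For $n\geq3$ these bounds are at most $(n-1)^2$ and $n^2+\log_2a$, respectively.
\end{theorem}

\begin{proof}
Adding a high power of $\fm$ to each factor of $\fa$ preserves log canonicity and does not change $a$. So we may assume that the factors are $\fm$-primary.

There is a dense open set $U$ of linear coordinate systems, stable under permutations, all of whose coordinate subspaces satisfy Lemma \ref{section}. We start the algorithm for $v=\ord_E$ with a system in $U$. In operation (b), the matrices that keep the system in $U$ form an open set containing the identity. So we can stay in $U$ throughout.

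Let $N_i$ be the greatest common divisor of the numbers $v(e)$ and $t$ of step $i$. If there is a next step, then $N_i$ is its value of $v(e)$. The sequence $N_i$ is non-increasing, and a ramified step at least halves it. Call a ramified step $i$ {\em early} if $N_{i+1}>2^na$, and {\em late} otherwise. This makes sense because the last step is not ramified. The early steps precede the late ones.

Suppose that there are at least $J=\lfloor\log_2\binom ns\rfloor+1$ early steps in rank $s$. The first $J$ of them are consecutive. Since $2^J\leq2\binom ns\leq2^n$, the step that follows them has $t>2^na\geq2^Ja$. We can therefore take $\tau<1$ in Proposition \ref{key}, and Lemma \ref{section}(1) gives $2^J\leq\binom ns$. This is a contradiction. So there are at most $\lfloor\log_2\binom ns\rfloor$ early steps in rank $s$.

If $a<2^{-n}$ there is no late step. Otherwise let $i$ be the first late step, if there is one. Then $N_{i+1}\leq2^na$, so at most $n+\log_2a$ ramified steps come after step $i+1$. There are thus at most $n+2+\log_2a$ late steps. We conclude by (\ref{count}).
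\end{proof}

\begin{theorem}\label{lct}
Let $\Ic$ be a non-zero proper ideal in $k[[x_1,\dots,x_n]]$.
\begin{enumerate}
\item If $n\geq3$, every divisor computing $\lct(\Ic)$ has depth at most $(n-1)^2$.
\item For all $n\geq2$, some divisor computing $\lct(\Ic)$ is reached by the Newton algorithm in $d\leq1+b(n-1)\leq(n-1)^2$ steps. On the $d$-th Newton polyhedron of $\Ic$, the half-line spanned by $(\nu,1,\dots,1)$ enters at the point
$$\frac1{\lct(\Ic)}\,(\nu,1,\dots,1),$$
where the Jacobian at that stage is a unit times $e^{\nu-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a computing divisor. By our convention we may assume that it is centred at the origin, at the cost of decreasing $n$; the case of one variable is trivial. Then (1) is Theorem \ref{main} for $\fa=\Ic^{\lct(\Ic)}$.

For (2), replace $\Ic$ by $\Ic+\fm^N$ with $N$ large. The threshold does not change, and every divisor computing it for the new ideal also computes it for the old one. Among these divisors choose $E$ whose centre on the blow-up of the origin has the largest dimension. Run the algorithm for $E$ as in the proof of Theorem \ref{main}.

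Suppose that a ramified step $R\to R'$ occurs in rank $s$. The ideal $\fm R'$ is principal, and the residue field of $R'$ has transcendence degree $s-1$. So the centre of $E$ on the blow-up has dimension less than $s$, and Lemma \ref{section}(2) applies. Since $\lambda(\ord_E)=0$, we can take $\tau$ arbitrarily small in Proposition \ref{key}. Hence there are at most $\lfloor\log_2\binom{n-1}{s-1}\rfloor$ ramified steps in rank $s$, and at most $1+b(n-1)$ steps in all.

On the last polyhedron every invariant (\ref{invariant}) is at least $\lct(\Ic)$, with equality for the weight defining $E$. This is the final assertion.
\end{proof}

For $n=2$ the bound in (2) is $1$. For $\fm$-primary ideals we thus recover \cite[Theorem 6.5]{CV}.

\medskip
The {\em minimal log discrepancy} of $\fa$ at the origin is the infimum of $\lambda(\ord_E)$ over the divisors $E$ centred there. If $\fa$ is not log canonical it is $-\infty$, and then every such $E$ with $\lambda(\ord_E)<0$ is said to compute it.

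\begin{cor}\label{mld}
Let $n\geq3$. The minimal log discrepancy of any $\br$-ideal $\fa$ at a closed point of a smooth $n$-fold over $k$ is computed by a divisor obtained by at most $n^2+\log_2n$ weighted blow-ups. If $\fa$ is log canonical, every divisor computing it has this property.
\end{cor}

\begin{proof}
In the log canonical case the blow-up of the point shows that the minimal log discrepancy is at most $n$, and Theorem \ref{main} applies.

Otherwise, adding a high power of $\fm$ to each factor gives an $\br$-ideal $\fa'$ that is still not log canonical. Its threshold is less than $1$ and is computed by a divisor $E$ centred at the origin. Then $A(\ord_E)<\ord_E\fa'\leq\ord_E\fa$, and $d(E)\leq(n-1)^2$ by Theorem \ref{main}.
\end{proof}

The coefficient of $T^m$ in the motivic zeta function of $\Ic$ is the measure of the set $V_m$ of arcs through the origin along which $\Ic$ has order $m$. The order along the generic arc of an irreducible cylinder $C\subset V_m$ is a valuation $q\ord_E$, with $q$ a positive integer, and the codimension of $C$ in the arc space of $\ba^n$ is at least $qA(\ord_E)$ \cite[Section 2]{ELM}. In particular this codimension is at least $m\lct(\Ic)$. Deep divisors stay far from this bound, uniformly in $\Ic$ and $m$.

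\begin{cor}\label{zeta}
Let $n\geq3$, and let $C\subset V_m$ be an irreducible cylinder whose divisor $E$ has depth $d>(n-1)^2$. Then
$$\operatorname{codim}C\geq m\lct(\Ic)+2^{\,d-n^2}.$$
\end{cor}

\begin{proof}
For $\fa=\Ic^{\lct(\Ic)}$ we have $\operatorname{codim}C-m\lct(\Ic)\geq q\lambda(\ord_E)$. Theorem \ref{main} gives $\lambda(\ord_E)\geq2^{d-n^2}$.
\end{proof}

\section{Ideals of large depth}

\begin{theorem}\label{lower}
Let $m\geq2$ and $n=m(m+1)/2$. There is an $\fm$-primary ideal in $k[[x_1,\dots,x_n]]$ whose log canonical threshold is computed by a unique divisor, and this divisor has depth at least $m$.
\end{theorem}

We construct the ideal first. Arrange the variables in a symmetric $m\times m$ matrix $x$, and let $I_j$ be the ideal of its $j\times j$ minors. Over $k(x)$ write
$$x=L\diag(d_1,\dots,d_m)L^T$$
with $L$ lower unitriangular.

Blowing up the rank loci in increasing order gives the classical model of complete quadrics, a $GL_m$-equivariant log resolution of all the $I_j$ (compare \cite{DP}). It is covered by the translates of the chart with coordinates $d_1,d_2/d_1,\dots,d_m/d_{m-1}$ and the entries of $L$ below the diagonal. The first $m$ coordinates define the boundary divisor. In this chart $I_j=(d_1\cdots d_j)$, and
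$$dx=\pm\prod_{j=1}^m(d_1\cdots d_j)\ \ dL\wedge d\log d_1\wedge\dots\wedge d\log d_m .$$
Hence $A(u)\geq\sum_ju(I_j)$ for every divisorial valuation $u$. Equality holds exactly when $u$ is monomial with respect to the boundary. Such a $u$ is $GL_m$-invariant and is determined by the numbers $u(I_j)$.

Let $v$ be the valuation of this type with $v(d_i)=h_i=(2n+1)^{i-1}$. Let $N$ be a common multiple of the $v(I_j)$, and put
$$\Ic=\sum_{j=1}^mI_j^{\,N/v(I_j)}.$$
This ideal is $\fm$-primary, and
$$\frac{u(\Ic)}N=\min_j\frac{u(I_j)}{v(I_j)}\leq\frac{\sum_ju(I_j)}{\sum_jv(I_j)}\leq\frac{A(u)}{A(v)} .$$
Equality holds throughout exactly for the multiples of $v$. So $v$ is the only divisor computing $\lct(\Ic)$. To bound its depth we show that a Newton map can reach only one new value $h_l$.

\begin{lemma}\label{scale}
Let $R$ occur in a Newton chain for $v$, with Jacobian $\Delta$. If $2v(\Delta)<h_l$, then $v(z)\leq h_l$ for every regular parameter $z$ of $R$.
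\end{lemma}

\begin{proof}
The ring $R$ is the completion of a local ring $S$ of a smooth variety, whose function field is finite over $k(x)$ and unramified at $v$. By approximation we may assume that $z\in S$. We work in the completion of this function field at $v$, to which all derivations of $k(x)$ extend continuously. Call an operator {\em bounded} if it never decreases $v$.

Since $v$ is invariant, the derivation $x\mapsto\xi x+x\xi^T$ is bounded for every constant matrix $\xi$. It is then bounded for every matrix $\xi$ over $k(x)$ with $v(\xi)\geq0$. Let $\nabla z$ be the symmetric matrix with $dz=\tr(\nabla z\,dx)$; its entries lie in $S[1/\Delta]$. Applying these derivations to $z$ gives
\begin{equation}\label{tangent}
v(x\nabla z)\geq v(z).
\end{equation}

A subscript $2$ will denote the block of rows and columns $l,\dots,m$. Let $Y=L_2\diag(d_l,\dots,d_m)L_2^T$ be the Schur complement. Its entries $Y_b$ have value at least $h_l$, and its first entry is $d_l$. Let $\partial_b$ be the partial derivatives with respect to the corresponding entries of $x$, so that $\partial_bY_{b'}=\delta_{bb'}$. For a constant matrix $\eta$, the choice $\xi=L\diag(0,L_2^{-1}\eta L_2)L^{-1}$ shows that
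$$D_\eta=\sum_b(\eta Y+Y\eta^T)_b\,\partial_b$$
is bounded. In particular $D=\sum_bY_b\partial_b$ is bounded.

For $f\in S[1/\Delta]$ put
$$f^0=\sum_\alpha\frac{(-Y)^\alpha\,\partial^\alpha f}{\alpha!}=\sum_{i\geq0}(-1)^i\binom Di f .$$
The derivations $\Delta\partial_b$ preserve $S$, so $v(\partial^\alpha f)+2|\alpha|v(\Delta)$ is bounded below. As $2v(\Delta)<h_l$, the series converges. The map $f\mapsto f^0$ is a bounded ring homomorphism, and $\partial_b(f^0)=0$ for all $b$. Moreover
$$x^0=L\diag(d_1,\dots,d_{l-1},0,\dots,0)L^T .$$
Put $G=(\nabla z)^0$. By (\ref{tangent}) we have $v(x^0G)\geq v(z)$. So the first $l-1$ rows of the symmetric matrix $L^TGL$ have value at least $v(z)-h_l$.

For the remaining block, observe that
$$\sum_bY_b\,(\partial_bz)^0=\sum_{i\geq0}(-1)^i\binom{D-1}i Dz$$
has value at least $v(z)$. The $D_\eta$ kill the coefficients $(\partial_bz)^0$ and act irreducibly on the $k$-span of the $Y_b$. By Burnside's theorem they generate all endomorphisms of this span. Hence $v\big(d_l(\partial_bz)^0\big)\geq v(z)$ for each $b$, that is, $v(G_2)\geq v(z)-h_l$. Since $(L^TGL)_2=L_2^TG_2L_2$, we obtain
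$$v(G)\geq v(z)-h_l .$$

Finally, there is a derivation $\theta$ of $S$ with $\theta z=1$. Applying $f\mapsto f^0$ to $\tr(\nabla z\ \theta x)=1$ shows that $v(G)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that $R_1\to\dots\to R_d$ is a Newton chain with $d<m$, and that $v$ is monomial on $R_d$. Let $\Delta_i$ be the Jacobian of $R_i$. Let $s_i$ be the sum of the values of the coordinates used on $R_i$, so that $v(\Delta_{i+1})\leq v(\Delta_i)+s_i$.

If $v(\Delta_i)<h_i/2$, then Lemma \ref{scale} gives
$$v(\Delta_i)+s_i<h_i/2+nh_i=h_{i+1}/2 .$$
Since $\Delta_1=1$, this holds for all $i\leq d$ by induction. By (\ref{sum}) and (\ref{jac}) we get $A(v)=v(\Delta_d)+s_d<h_m/2$. This contradicts $A(v)\geq v(I_m)\geq h_m$.
\end{proof}

\noindent{\bf Example 1 {\rm (continued)}.} The ideal is $I_1^4+I_2$ for $m=2$. It comes from the construction above with $(h_1,h_2)=(1,3)$. So its threshold is the invariant $5/4$ found on the second Newton polygon, and only one divisor $v$ computes it. Every regular parameter of $R_1$ has value $1$, while $A(v)=5$. Hence $v$ is not monomial in any coordinates, and its depth is exactly $2$.

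\begin{thebibliography}{ELM}

\bibitem[CV]{CV} {\sc P. Cassou-Nogu\`es and W. Veys}
\emph{The Newton tree: geometric interpretation and applications to the motivic zeta function and the log canonical threshold}, arXiv:1310.8260.

\bibitem[DP]{DP} {\sc C. De Concini and C. Procesi}
\emph{Complete symmetric varieties}, Invariant theory (Montecatini, 1982), Lecture Notes in Math. 996, Springer, 1983, 1-44.

\bibitem[ELM]{ELM} {\sc L. Ein, R. Lazarsfeld and M. Musta\c t\u a}
\emph{Contact loci in arc spaces}, Compos. Math. 140 (2004), 1229-1244.

\bibitem[H]{H} {\sc S. Helmke}
\emph{On Fujita's conjecture}, Duke Math. J. 88 (1997), 201-216.

\bibitem[I]{I} {\sc S. Ishii}
\emph{A bound of the number of weighted blow-ups to compute the minimal log discrepancy for smooth 3-folds}, Math. Proc. Cambridge Philos. Soc. 176 (2024); arXiv:2105.11945.

\bibitem[JM]{JM} {\sc M. Jonsson and M. Musta\c t\u a}
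\emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012), 2145-2209.

\bibitem[Ka]{Ka} {\sc M. Kawakita}
\emph{Divisors computing the minimal log discrepancy on a smooth surface}, Math. Proc. Cambridge Philos. Soc. 163 (2017), 187-192.

\bibitem[KSC]{KSC} {\sc J. Koll\'ar, K. Smith and A. Corti}
\emph{Rational and nearly rational varieties}, Cambridge Studies in Advanced Mathematics 92, Cambridge University Press, 2004.

\bibitem[L]{L} {\sc R. Lazarsfeld}
\emph{Positivity in algebraic geometry II}, Ergebnisse der Mathematik 49, Springer, 2004.

\end{thebibliography}
\end{document}
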